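# Diagonalization at the bit cost of matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that any complex $n\times n$ matrix can be diagonalized, and reduced to Schur form, with backward error $2^{-b}$ in $\tilde O(n^\omega b)$ bit operations on numbers of $O(b+\log n)$ bits. This is the cost of one product of $b$-bit matrices, and it is optimal up to factors polylogarithmic in $n$ and $b$. The algorithm is randomized. Its main ingredient is a deterministic routine that locates a cluster of eigenvalues, using preconditioners that are computed at low precision and applied at high precision, recursively.

## 1. Introduction

Logarithms are to base 2. We write $\|\cdot\|$ for the spectral norm, $\kappa(V)=\|V\|\|V^{-1}\|$, and $D(z,r)$ for a closed disc. A *$w$-bit number* is a complex fixed-point number with at most $w$ bits on each side of the binary point. The notation $\tilde O$ hides powers of $\log n$ and of the logarithm of the number of bits. It does not hide powers of $b$.

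Let $\omega\ge2$ be any constant such that $n\times n$ matrices of $w$-bit integers can be multiplied exactly in $\tilde O(n^\omega w)$ bit operations on $O(w+\log n)$-bit numbers. Any constant above the matrix multiplication exponent will do, by recursive use of a rational bilinear algorithm.

### Previous results

Let $\delta=2^{-b}$ be the permitted backward error.

- Banks, Garza-Vargas, Kulkarni and Srivastava [2] diagonalize any matrix with $O(n^\omega\log^2(n/\delta))$ operations on $O(\log^4(n/\delta)\log n)$-bit numbers. This is $\tilde O(n^\omega b^6)$ bit operations. They ask [2, §6] for smaller powers of $\log(1/\delta)$ in the running time and the precision.
- Colbrook [3], solving Problem 3.3 of [1], computes a Schur form with $O(n^3\log^2(n/\delta))$ operations on $O(\log(n/\delta))$-bit numbers. This is $\tilde O(n^3b^3)$ bit operations. His deterministic algorithm [4] is nearly cubic in exact unit-cost arithmetic.
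- For Hermitian matrices, Shah [13] obtains logarithmic precision in nearly matrix multiplication time.
- Eigenvalues alone can be found from the exact characteristic polynomial [8] by fast root finding [11]. The cost is nearly linear in $b$, but the exponent of $n$ in [8] is about $2.7$, and would be $2.5$ even if $\omega=2$.

Villard [14] recently computed the characteristic polynomial in $O(n^\omega)$ ring operations. We expect that a multimodular variant would give another way to locate clusters within our time bound. That route needs $\Theta(nb)$-bit numbers, and we do not use it.

The algorithms of [2, 3, 13] bisect the spectrum geometrically. A tight cluster can survive $\Theta(b)$ bisections, each performed with at least $b$ bits. Even with ideal subroutines, this approach gives a bound quadratic in $b$.

### New results

**Theorem 1.** Let $n\ge2$, $b\ge1$, $\delta=2^{-b}$, and let $A\in\mathbb C^{n\times n}$ satisfy $\|A\|\le1$. A randomized algorithm outputs matrices $V,U$, a diagonal $D$ and an upper triangular $T$ such that, with probability at least $3/4$,
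$$\|A-VDV^{-1}\|\le\delta,\qquad \kappa(V)\le 200\,n^2/\delta,$$
$$\|A-UTU^*\|\le\delta,\qquad \|U^*U-I\|\le\delta,$$
and the columns of $V$ have norms in $[1/2,2]$. The algorithm uses $\tilde O(n^\omega b)$ bit operations. Every number that it reads or computes has $O(b+\log n)$ bits.

Section 7 shows conversely that multiplication of $b$-bit matrices reduces to diagonalization. So the correct power of $\log(1/\delta)$ is one, for both the precision and the total bit cost.

The algorithm is not practical: the constants in Section 5 are enormous, and we have not tried to reduce them.

Call $X\in\mathbb C^{n\times n}$ **$K$-regular** if $\|X\|\le1$, its eigenvalues are pairwise at least $2^{-K}$ apart, and it has an eigenvector matrix of condition number at most $2^K$. We always take $K\ge\log(2n)$ to be an integer. Call a disc **heavy** if it contains at least $3n/4$ eigenvalues. Let $D(z_*,\rho)$ be a heavy disc of least radius. For $n\ge2$ it contains at least two eigenvalues, so $\rho\ge2^{-K-1}$.

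**Theorem 2.** Let $n\ge2$, and let $X$ be $K$-regular with $O(K)$-bit entries. A deterministic algorithm outputs $O(\log K)$ points, one of which is within $O(\rho)$ of $z_*$. It uses $\tilde O(n^\omega K)$ bit operations on $O(K)$-bit numbers.

### The idea

Higham, Tisseur, Webb and Zhou [7] compute a preconditioner for the symmetric eigenproblem at low precision and apply it with two high-precision matrix products. The result is so well scaled that it can be rounded to a lower precision without damage to its eigenvalues.

We use this principle recursively on the pencil $X-wI$. Our preconditioners act on the left, on the right, and on the variable $w$. The action on $w$ zooms in on the cluster. The other two keep the pencil well scaled, so that its leading bits remain informative. The precisions are scheduled as in the fast gcd algorithm of Knuth and Schönhage [12].

The progress argument uses the convexity of Kempf and Ness [9], in the trust-region style of operator scaling [15]. The matrix $H$ in Section 4 is a regularized, discrete form of the dichotomy matrix of Bulgakov, Godunov and Malyshev [10].

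## 2. Arithmetic and quoted facts

The next lemma combines standard block recursion (compare [5]) with Newton refinement.

**Lemma 3.** Let $K\ge\log(2n)$. Consider a sum, product, inverse or Cholesky factorization of matrices of order at most $n$ and norm at most $2^K$. In the last two cases, assume that the inverse also has norm at most $2^K$. Given the arguments with error $2^{-p-O(K)}$, one can compute the result with error $2^{-p}$ in $\tilde O(n^\omega(p+K))$ bit operations on $O(p+K)$-bit numbers.

*Proof.* For Hermitian $E$, let $\Phi(E)$ be its lower triangle with the diagonal halved. If $H=LL^*$, then $dL=L\,\Phi(L^{-1}\,dH\,L^{-*})$. So Cholesky factorization, like the other operations, is $2^{O(K)}$-Lipschitz within distance $2^{-K-1}$ of its argument. We may therefore treat the arguments as exact.

It suffices to compute $R(H)=L^{-1}$, because $L=HR(H)^*$ and $Z^{-1}=R^*RZ^*$ with $R=R(Z^*Z)$. Split $H$ into halves. Then
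$$R(H)=\begin{pmatrix}R_1&0\\-R_2FR_1&R_2\end{pmatrix},\quad R_1=R(H_{11}),\quad F=H_{21}R_1^*,\quad R_2=R(H_{22}-FF^*).$$
Compute $R_1$ and $R_2$ recursively with error $2^{-cK}$. The spectral bounds of $H$ pass to $H_{11}$ and to the Schur complement. Rounding therefore increases $K$ by at most one per level.

For a large constant $c$, the assembled matrix $R$ has residual $E=RHR^*-I$ with $\|E\|_F\le1/8$. The update $R\leftarrow(I-\Phi(E))R$ gives a residual of Frobenius norm at most $4\|E\|_F^2$. So $O(\log(p+K))$ updates, rounded to $O(p+K)$ bits, reduce the residual to $2^{-p-cK}$. Since $RL$ is the Cholesky factor of $I+E$, the error in $R$ is then at most $2^{-p}$.

There are two half-size calls at each node, and $\omega\ge2$. The cost bound follows. ∎

The lemma extends at once to any bounded number of such operations. We also use three known facts.

**(F1)** [2, Theorem 3.6]. Let $\|A\|\le1$ and $0<\gamma<1/2$. Let $G$ have independent centred complex Gaussian entries of variance $1/n$. For $x,y>0$, with probability at least
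$$1-\frac{9n^3}{\gamma^2x^2}-\frac{576\,x^8y^6n^8}{\gamma^8}-2e^{-2n},$$
we have $\|G\|<4$, and $A+\gamma G$ has eigenvalue gaps above $y$ and an eigenvector matrix of condition number below $x$.

**(F2)** [3, Lemma 4.1]. Let $Y$ have order $n$, eigenvalue gaps at least $y$, and an eigenvector matrix of condition number at most $x$. If $\|E\|\le y/(16\sqrt n\,x)$, then the eigenvalues of $Y+E$ match those of $Y$ to within $x\|E\|$. Also, $Y+E$ has an eigenvector matrix of condition number at most $3x$.

**(F3)** [3, Lemmas 3.2 and 3.3]. There is an absolute constant $c$ with the following property. Let $S_0$ have an eigenvector matrix of condition number at most $x$, and let its eigenvalues satisfy $|s|\le R$ and $|\operatorname{Re}s|\ge1/R$. Run $N$ steps of $S\leftarrow(S+S^{-1})/2$, with errors at most $\varepsilon\le(2xRN)^{-c}$ in the input and in each step. Then every computed iterate is within $(2xRN)^c\varepsilon$ of the exact one.

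## 3. Scaling a pencil locates the cluster

In Sections 3–5, a *pencil* is a pair $M=(A,B)$ of $n\times n$ matrices. Put $M(w)=A+wB$ and
$$\|M\|=\max_{|x|^2+|y|^2=1}\|xA+yB\|.$$
A *transformation* is a triple $\tau=(P,Q,g)\in GL_n\times GL_n\times GL_2$. It acts by
$$\tau M=\big(P(g_{11}A+g_{12}B)Q,\ P(g_{21}A+g_{22}B)Q\big).$$
Products of transformations denote composition. We have $\|\tau M\|\le\|P\|\|Q\|\|g\|\|M\|$, so unitary triples preserve the norm. Define
$$\chi(\tau)=\tfrac1n\log|\det P\det Q|+\tfrac12\log|\det g|,$$
$$\ell(\tau)=\log(\|P\|\|Q\|),\qquad d(\tau)=\log\max(\|g\|,\|g^{-1}\|).$$
Under composition, $\chi$ is additive, and $\ell$ and $d$ are subadditive. Call $\tau$ **feasible** for $M$ if $\|\tau M\|\le1$. We shall approximately maximize $\chi$ over feasible transformations.

**Lemma 4 (interpolation).** Let $\|M\|\le1$, let $\tau$ be feasible for $M$, and let $0\le\theta\le1$. There is a feasible $\sigma$ with $\chi(\sigma)=\theta\chi(\tau)$, $\ell(\sigma)=\theta\ell(\tau)$ and $d(\sigma)=\theta d(\tau)$.

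*Proof.* By polar decomposition and unitary invariance, we may assume that $P,Q,g$ are positive definite. The function $\zeta\mapsto(P^\zeta,Q^\zeta,g^\zeta)M$ is holomorphic and bounded on $0\le\operatorname{Re}\zeta\le1$. Imaginary powers are unitary, so its norm is at most 1 on both boundary lines. By the three-lines theorem, $\sigma=(P^\theta,Q^\theta,g^\theta)$ is feasible. ∎

Now let $X=V\operatorname{diag}(\lambda_i)V^{-1}$ be $K$-regular, with $\kappa(V)\le2^K$. For $z\in\mathbb C$ and $r>0$, put
$$M_X=(X,-I),\qquad g_{z,r}=\begin{pmatrix}1&z\\0&r\end{pmatrix}.$$
Then $g_{z,r}M_X=(X-zI,-rI)$ and $g_{c,s}\,g_{z,r}=g_{z+rc,\,rs}$. Define
$$\varphi(z,r)=\frac1n\sum_i\log\max(r,|\lambda_i-z|)-\frac12\log r .$$

**Lemma 5.**

(a) If $\tau=(P,Q,g_{z,r})$ is feasible for $M_X$, then $\chi(\tau)\le-\varphi(z,r)+\frac12$.

(b) There is such a feasible transformation $\tau_{z,r}$ with $\chi(\tau_{z,r})=-\varphi(z,r)-\frac12$ and $\ell(\tau_{z,r})\le K-\log r$.

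*Proof.* Put $\mu_i=\max(r,|\lambda_i-z|)$. For $|w|=1$, feasibility gives
$$|\det P\det Q|\prod_i|\lambda_i-z-rw|\le2^{n/2}.$$
The mean of $\log|\lambda_i-z-rw|$ over the unit circle is $\log\mu_i$. This proves (a). For (b), take $P=2^{-1/2}\operatorname{diag}(\mu_i^{-1})V^{-1}$ and $Q=V$. ∎

Write $\Delta(z,r)=\varphi(z,r)-\varphi(z_*,\rho)$.

**Lemma 6.** Suppose $|z-z_*|\ge2\rho$ and $\Delta(z,r)\le\Lambda$. Then $|z-z_*|\le2^{4\Lambda+4}\rho$. Moreover, $h=g_{z_*,\rho}\,g_{z,r}^{-1}$ satisfies $\|h^{\pm1}\|\le2^{4\Lambda+5}$.

*Proof.* Put $R=\max(r,|z-z_*|)$, $a=\log(R/\rho)\ge0$ and $a'=\log(R/r)\ge0$. Consider the ratio
$$\max(r,|\lambda_i-z|)\,/\,\max(\rho,|\lambda_i-z_*|).$$
It is at least $R/(2\rho)$ for the fraction $\alpha\ge3/4$ of eigenvalues that lie in $D(z_*,\rho)$. For the others it is at least $r/(2R)$, because $|\lambda_i-z_*|\le|\lambda_i-z|+R$. Hence
$$\Lambda\ge\alpha(a-1)-(1-\alpha)(a'+1)-\tfrac12(a-a')=(\alpha-\tfrac12)(a+a')-1.$$
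So $a+a'\le4\Lambda+4$, which gives the first claim.

For the second, $h=g_{(z_*-z)/r,\ \rho/r}$. Thus $\|h\|\le\sqrt3R/r$ and $\|h^{-1}\|=\|h\|/\det h\le\sqrt3R/\rho$. ∎

## 4. A preconditioner from the leading bits

The next lemma is the central estimate. From $O(q+\log n)$ bits of a pencil, it finds a two-sided preconditioner that is almost as good as every preconditioner with $\ell\le q$. It assumes nothing about the spectrum or the conditioning of the pencil.

Write $\bar q=q+\lceil\log n\rceil$.

**Lemma 7.** Let $q\ge1$ be an integer and let $\|M\|\le1$. Given any approximation to $M$ with error at most $2^{-c\bar q}$, where $c$ is an absolute constant, one can compute triangular matrices $P,Q$ such that:

1. $(P,Q,I)$ is feasible for $M$.
2. $\|P\|\le2^{q+1}$, $\|P^{-1}\|\le2$, $\|Q\|\le1$ and $\|Q^{-1}\|\le2^{q+2}$.
3. $\chi(P,Q,I)\ge\chi(P_0,Q_0,I)-4$ for every feasible $(P_0,Q_0,I)$ with $\|P_0\|\|Q_0\|\le2^q$.

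The cost is $\tilde O(n^\omega q)$ bit operations on $O(\bar q)$-bit numbers.

*Proof.* Put $\eta=2^{-q}$, and let $N$ be the least power of two with $N\ge2q+2$. Define
$$W(w)=M(w)M(w)^*+\eta^2I,\qquad H=\frac1N\sum_{w^N=1}W(w)^{-1},\qquad Y=I+A^*HA.$$
On the unit circle, $\eta^2I\preceq W\preceq3I$. Hence $I/3\preceq H\preceq\eta^{-2}I$ and $I\preceq Y\preceq2\eta^{-2}I$. Use Cholesky factorization to choose triangular $P,Q$ with
$$P^*P=H,\qquad Q^*YQ=I/4.$$
We first analyse these exact matrices, and then round them.

*Feasibility.* For a vector $v$, the norm $\|PBv\|$ is the root mean square of $\|W(w)^{-1/2}wBv\|$ over the $N$th roots of unity. We have $wB=M(w)-A$ and $\|W(w)^{-1/2}M(w)\|\le1$. Minkowski's inequality gives
$$\|PBv\|\le\|v\|+\|PAv\|.$$
Thus $B^*HB\preceq2Y$. It follows that $\|PAQ\|^2\le1/4$ and $\|PBQ\|^2\le1/2$. Therefore
$$\|(P,Q,I)M\|\le\sqrt3/2.\tag{1}$$

*The determinant.* By the definitions,
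$$|\det P\det Q|^{-2}=4^n\,\frac{\det Y}{\det H}=4^n\det(H^{-1}+AA^*).\tag{2}$$
Let $\mathcal T$ be the block circulant operator $(\mathcal Tx)_k=Ax_k+Bx_{k+1}$, with indices modulo $N$. Put $\mathcal C=\mathcal T\mathcal T^*+\eta^2I$. The discrete Fourier transform turns $\mathcal C$ into $\bigoplus_{w^N=1}W(w)$. In particular, each diagonal block of $\mathcal C^{-1}$ equals $H$.

For $0\le k<N$, define the Schur complement $S_k$ by
$$v^*S_kv=\min\{y^*\mathcal Cy:\ y_0=v,\ \ y_j=0\text{ for }k<j<N\}.$$
Then
$$3I\succeq S_0\succeq\dots\succeq S_{N-1}=H^{-1}\succeq\eta^2I.$$
If $y_{N-1}=0$, then $(\mathcal T^*y)_0=A^*y_0$. So $S_{N-2}\succeq AA^*$, and hence
$$H^{-1}+AA^*\preceq2S_{N-2}.\tag{3}$$

The number $\det S_k$ is the principal minor of $\mathcal C$ on blocks $0,\dots,k$ divided by the minor on blocks $1,\dots,k$. Since $\mathcal C$ is circulant, these ratios telescope. Using $3/\eta^2\le2^N$, we get
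$$\prod_{w^N=1}\det W(w)=\prod_{k=0}^{N-1}\det S_k\ge(\det S_{N-2})^N(\eta^2/3)^n\ge(2^{-n}\det S_{N-2})^N.$$
Together with (2) and (3), this gives
$$|\det P\det Q|^{-2}\le16^n\max_{|w|=1}\det W(w).\tag{4}$$

*Comparison.* Let $P_0,Q_0$ be as in item 3. Rescale them by reciprocal scalars so that $\|P_0\|^2=\|Q_0\|^2\le1/\eta$. For $|w|=1$, put $Z=P_0M(w)Q_0$. Then
$$\begin{pmatrix}P_0&0\\0&Q_0^*\end{pmatrix}\begin{pmatrix}M(w)&\eta I\\-\eta I&M(w)^*\end{pmatrix}\begin{pmatrix}Q_0&0\\0&P_0^*\end{pmatrix}=\begin{pmatrix}Z&\eta P_0P_0^*\\-\eta Q_0^*Q_0&Z^*\end{pmatrix}.$$
The middle factor on the left has determinant $\det W(w)$. The right side has norm at most $\sqrt2+1$. Hence
$$|\det P_0\det Q_0|^2\det W(w)\le(1+\sqrt2)^{2n}.$$
By (4),
$$\chi(P,Q,I)\ge\chi(P_0,Q_0,I)-\log(4+4\sqrt2)>\chi(P_0,Q_0,I)-3.3.\tag{5}$$

*Computation.* We cannot afford $N$ inversions, so we use cyclic reduction. On the unit circle, $W(w)=F+wE+\bar wE^*$, where $F=AA^*+BB^*+\eta^2I$ and $E=BA^*$. Direct multiplication gives
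$$\tfrac12\big(W(w)^{-1}+W(-w)^{-1}\big)=W'(w^2)^{-1},$$
where $W'$ has the same form with
$$F'=F-EF^{-1}E^*-E^*F^{-1}E,\qquad E'=-EF^{-1}E.$$
After $\log N$ reductions, the value at $w=1$ is $H^{-1}$.

The map $W\mapsto W'$ is a harmonic mean, so it is homogeneous and monotone in the Loewner order. The bounds $\eta^2I\preceq W\preceq3I$ therefore persist. They also hold for $F$, which is the mean of $W$ over the circle. For the same reason, bounds $(1-\varepsilon)W\preceq\tilde W\preceq(1+\varepsilon)W$ persist, so a reduction does not amplify earlier relative errors.

Hence Lemma 3, with $O(\bar q)$ bits, yields triangular approximations to $P$ and $Q$ with error at most $2^{-q-7}$ at the stated cost. These have the forms $(I+E_1)P$ and $Q(I+E_2)$ with $\|E_1\|,\|E_2\|\le1/40$. Items 1–3 now follow from (1), the bounds on $H$ and $Y$, and (5). ∎

## 5. Proof of Theorem 2

### One low-precision step

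Fix $t=1000$ and the finite set
$$\Gamma=\{g_{c,s}:\ c\in4^{-t}\mathbb Z[i],\ |c|\le4^t,\ s=2^j,\ j\in\mathbb Z,\ |j|\le2t\}.$$
Put $\beta=2^{-2t-1}$. Every $g\in\Gamma$ has $\|g\|\le1/\beta$ and $\|g^{-1}\|\le2^{5t}$.

Let $q\ge6t$ and $\|M\|\le1$. A **step** does the following.

1. For each $g\in\Gamma$, apply Lemma 7 to $\beta gM$, and form the candidate $(\beta P,Q,g)$.
2. Compute $\chi$ of each candidate to within $1/4$, using the diagonals of $P$ and $Q$.
3. Return the candidate $\sigma$ with the largest computed value.

A step needs $M$ only to within $2^{-c\bar q}$ and costs $\tilde O(n^\omega q)$ bit operations.

**Lemma 8.** The transformation $\sigma$ is feasible for $M$, and its norm as a linear map on pencils is at most $2^{q+1}$. Also, $\ell(\sigma^{-1})\le2q$ and $d(\sigma^{-1})\le5t$.

Suppose $\tau$ is feasible for $M$, and $\theta\in[0,1]$ satisfies $\theta\ell(\tau)\le q/2$ and $\theta d(\tau)\le t$. Then
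$$\chi(\sigma)\ge\theta\chi(\tau)-6.$$

*Proof.* The first assertions follow from items 1 and 2 of Lemma 7.

Lemma 4 gives a feasible $(P_0,Q_0,g_0)$ with $\chi=\theta\chi(\tau)$, $\|P_0\|\|Q_0\|\le2^{q/2}$ and $\|g_0^{\pm1}\|\le2^t$. By QR factorization, $g_0=aUg_{c,s}$ with $U$ unitary and $2^{-t}\le a\le2^t$. It follows that $|c|,s,1/s\le4^t$.

Round $s$ down to a power of two $s'$. Round both coordinates of $c$ towards zero to get $c'\in4^{-t}\mathbb Z[i]$. Then $g=g_{c',s'}$ belongs to $\Gamma$, and
$$g=h\,g_{c,s},\qquad h=g_{(c'-c)/s,\ s'/s},\qquad\|h\|\le2,\quad\det h\ge\tfrac12.$$
So $(aP_0/2,Q_0,g)$ is feasible for $M$ and has $\chi\ge\theta\chi(\tau)-3/2$.

Equivalently, $(aP_0/(2\beta),Q_0,I)$ is feasible for $\beta gM$. Its value of $\ell$ is at most $3t+q/2\le q$. By Lemma 7, the candidate for this $g$ has $\chi\ge\theta\chi(\tau)-11/2$. The inexact comparison loses at most another $1/2$. ∎

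### Many steps at the cost of one

**Lemma 9.** Let $q\ge6t$ and $mq=O(K)$. Let $M_0$ have $O(K)$-bit entries and norm at most 1. One can compute $\sigma_1,\dots,\sigma_m$, where each $\sigma_i$ is a valid step for the exact pencil $\sigma_{i-1}\cdots\sigma_1M_0$, in $\tilde O(n^\omega K)$ bit operations on $O(K)$-bit numbers.

*Proof.* Put $\varepsilon_l=2^{-c\bar q-(q+3)l}$. We describe a routine that receives the current pencil $M$ as an approximation $\tilde M$ with error at most $\varepsilon_l$. It performs $l$ steps and returns their product.

For $l=1$, it performs one step. Otherwise it splits $l=l_1+l_2$ into nearly equal parts and does the following.

1. *Compute a preconditioner at lower precision.* Round $\tilde M$ so that the total error is at most $\varepsilon_{l_1}$. Recursively obtain the product $\sigma'$ of $l_1$ steps.
2. *Apply it at the higher precision.* Form $\sigma'\tilde M$ from the unrounded $\tilde M$. By Lemma 8,
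$$\|\sigma'\tilde M-\sigma'M\|\le2^{(q+1)l_1}\varepsilon_l\le\varepsilon_{l_2}/4.$$
3. *Round and continue.* Round the result with error at most $\varepsilon_{l_2}/2$. Recursively obtain the product $\sigma''$ of $l_2$ further steps, and return $\sigma''\sigma'$.

Apart from its recursive calls, the routine makes $O(1)$ matrix products with $O(l\bar q)$-bit entries. So each of the $O(\log(2m))$ levels costs $\tilde O(n^\omega mq)$.

To keep all numbers within $O(K)$ bits, truncate the two matrix factors of a returned product to $CK$ fractional bits whenever they are longer. The factors of every partial product have norm at most $2^{(q+1)m}=2^{O(K)}$. So these truncations add an error of at most $2^{O(K)-CK}$ in item 2. For a large constant $C$, this is below the unused allowance $\varepsilon_{l_2}/4$. ∎

### Phases

Start with $(z,r)=(0,1)$ and $\Lambda=K$. While $\Lambda\ge500$, run the phase below and then replace $\Lambda$ by $0.9\Lambda$. Output the initial centre and the centre after each phase.

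A phase takes $m=\lceil(4\Lambda+5)/t\rceil$ steps, so there are $O(K)$ steps in all. The matrix $g_{z,r}$ will always be a product of one element of $\Gamma$ for each step taken. We can therefore fix in advance an integer $K_1=O(K)$, with $K_1\ge K$, such that $z$ and $r$ are always $K_1$-bit numbers and $|z|,r,1/r\le2^{K_1}$.

**Phase.**

1. Apply Lemma 7 with parameter $4K_1$ to $2^{-K_1-2}g_{z,r}M_X$, which has norm at most 1. Put $\tau_0=(2^{-K_1-2}P,Q,g_{z,r})$.
2. Put $q=\max(6t,\lceil9K_1/m\rceil)$. Use Lemma 9 to perform $m$ steps from $\tau_0M_X$. Write $\tau_i=\sigma_i\cdots\sigma_1\tau_0$.
3. The third component of $\tau_m$ has the form $g_{z',r'}$. Replace $(z,r)$ by $(z',r')$.

Since $mq=O(K)$, a phase costs $\tilde O(n^\omega K)$ bit operations on $O(K)$-bit numbers. There are $O(\log K)$ phases.

**Claim.** If $|z-z_*|\ge2\rho$ and $\Delta(z,r)\le\Lambda$, then $\Delta(z',r')\le0.9\Lambda$.

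*Proof.* Let $\tau_*=\tau_{z_*,\rho}$ be given by Lemma 5(b), and put $\xi_i=\chi(\tau_*)-\chi(\tau_i)$.

In item 1, the matrix factors of $\tau_{z,r}$, with the first multiplied by $2^{K_1+2}$, form a feasible competitor with $\ell\le3K_1+2\le4K_1$. Hence $\chi(\tau_0)\ge\chi(\tau_{z,r})-4$, and so $\xi_0\le\Lambda+4$.

The transformation $\tau_*\tau_i^{-1}$ is feasible for $\tau_iM_X$, and its value of $\chi$ is $\xi_i$. We have $\ell(\tau_*)\le2K+1\le3K_1$ and $\ell(\tau_0^{-1})\le5K_1+5\le6K_1$. By Lemmas 6 and 8,
$$\ell(\tau_*\tau_i^{-1})\le9K_1+2qm\le3qm,\qquad d(\tau_*\tau_i^{-1})\le4\Lambda+5+5tm\le6tm.$$
So Lemma 8 applies with $\theta=1/(6m)$, and gives
$$\xi_{i+1}\le(1-\theta)\xi_i+6.$$
Since $(1-\theta)^m\le e^{-1/6}<0.85$, we obtain $\xi_m\le0.85(\Lambda+4)+6m$. By Lemma 5,
$$\Delta(z',r')\le\xi_m+1\le0.874\,\Lambda+11\le0.9\,\Lambda.\qquad∎$$

Initially $\varphi(0,1)=0$ and $\varphi(z_*,\rho)\ge\frac12\log\rho$, so $\Delta(0,1)\le K$. If some output centre is within $2\rho$ of $z_*$, we are done. Otherwise the claim applies in every phase, and the final pair has $\Delta<500$. By Lemma 6, its centre is within $2^{2004}\rho$ of $z_*$. This proves Theorem 2. ∎

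## 6. Balanced divide and conquer

**Proposition 10.** Let $X$ be $K$-regular with $\|X\|\le1/2$. With probability at least $9/10$, one can compute all its eigenvalues and corresponding unit eigenvectors to within $2^{-K}$. The cost is $\tilde O(n^\omega K)$ bit operations on $O(K)$-bit numbers.

*Proof.* We may increase $K$ so that $K\ge10\log n+20$. We shall build a recursion tree of depth at most $h=\lceil75\log n\rceil$. Put $K'=K+2(h+1)=O(K)$ and $\varepsilon=2^{-CK'}$, where $C$ is a large constant.

The root holds $X$, rounded with error at most $\varepsilon$. Each child holds the restriction of its parent to an invariant subspace, written in an orthonormal basis and rounded with error at most $\varepsilon$.

Restriction does not increase the norm or decrease the gaps. It also does not increase the eigenvector condition number, since it selects columns of the eigenvector matrix. By (F2), each rounding multiplies that condition number by at most 3 and at worst halves the gaps. Hence every matrix in the tree is $K'$-regular.

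Consider a node with matrix $Y$ of order $k\ge2$. Heavy discs, $z_*$ and $\rho$ now refer to $Y$.

*Probes.* Let $J$ be a power of two that is a sufficiently large constant multiple of $n^2K$, up to a factor of two. A *probe* at $(z,r)$ chooses $u$ uniformly from $\{1+j/J:0\le j<J\}$. It then computes the spectral projector $\Pi$ of $Y$ for the disc $D(z,ur)$. Here $z$ and $r>0$ are $O(K)$-bit numbers.

Call the probe *safe* if $\big||\lambda-z|/r-u\big|\ge1/(2J)$ for every eigenvalue $\lambda$. Each eigenvalue excludes at most one value of $u$. So a probe is unsafe with probability at most $n/J$.

For a safe probe, every eigenvalue $\mu$ of $Z=(Y-zI)/(ur)$ satisfies $\big||\mu|-1\big|\ge1/(4J)$. The eigenvalues of $S_0=(I+Z)(I-Z)^{-1}$ then satisfy $|s|\le9J$ and $|\operatorname{Re}s|\ge1/(9J)$. The iterates $S_{j+1}=(S_j+S_j^{-1})/2$ obey
$$\tfrac12(I+S_j)=(I-Z^{2^j})^{-1}.$$
After $O(\log(JK))$ iterations, this approximates $\Pi$ to any prescribed accuracy $2^{-O(K)}$. By (F3) and Lemma 3, a safe probe costs $\tilde O(k^\omega K)$ bit operations on $O(K)$-bit numbers. Rounding the trace gives the exact number of eigenvalues in the disc.

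*A small heavy disc.* Apply Theorem 2 to $Y$. For each output point $z$, consider probes at $(z,2^j)$. The disc is not heavy for $j=-K'-3$, and it is heavy for a sufficiently large $j=O(K)$. Binary search finds a $j$ whose disc is not heavy, while the disc for $j+1$ is heavy.

The first of these discs cannot contain $D(z_*,\rho)$, so $2^j<|z-z_*|+\rho$. The second has radius below $2^{j+2}$. Hence the smallest heavy disc found has radius $O(\rho)$.

*A balanced split.* Given a heavy disc $D(z,r)$, make the 81 probes
$$\big(z+\tfrac r4(x+iy),\ \tfrac r4\big),\qquad x,y\in\{-4,\dots,4\}.$$
Their discs cover $D(z,r)$ and have radii below $r/2$. The fullest contains at least $k/108$ eigenvalues. If it is heavy, repeat with that disc.

No heavy disc has radius below $\rho$, so this stops after $O(1)$ rounds. We obtain a projector $\Pi$ whose rank lies in $[k/108,\,3k/4)$. Both $\Pi$ and $I-\Pi$ have rank at most $107k/108$, which gives the depth bound $h$.

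The whole tree uses $O(n\log^2K)$ probes. By the choice of $J$, all are safe with probability at least $0.95$.

*Bases.* Let $\Pi'$ be $\Pi$ or $I-\Pi$, and let $j$ be its rank. Draw a fresh $k\times j$ standard complex Gaussian matrix $\Omega$, and put $F=\Pi'\Omega$.

The nonzero singular values of a projector are at least 1. By unitary invariance, $\sigma_{\min}(F)$ is therefore at least the least singular value of a $j\times j$ standard complex Gaussian matrix. The latter is below $2^{-K}$ with probability at most $j4^{-K}$ [6].

Generate each Gaussian as $\sqrt{-\ln u_1}\,e^{2\pi iu_2}$, where $u_1,u_2$ are uniform on $[0,1]$. Except with probability $2^{1-K}$, we have $2^{-K}\le u_1\le1-2^{-K}$. The Gaussian then has modulus at most $\sqrt K$. Its first $O(K)$ bits can be computed from $O(K)$ random bits in $\tilde O(K)$ time [16]. At most $n^3$ Gaussians are used, so all these exceptional events have total probability below $0.05$.

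Factor $F^*F=LL^*$. The columns of $U=FL^{-*}$ are an orthonormal basis for the range of $\Pi'$. Use Lemma 3 to compute $U$ and the child $U^*YU$ with error at most $\varepsilon$.

*Assembly.* A leaf returns its entry and the vector $1$. A parent replaces each pair $(\tilde\lambda,v)$ from a child by $(\tilde\lambda,Uv)$, computed with error $O(\varepsilon)$. The exact matrix $U$ is an isometry, and $YU=U(U^*YU)$. So residuals and vector norms change by $O(\varepsilon)$ per level. At the root,
$$\|Xv_i-\tilde\lambda_iv_i\|=O(h\varepsilon),\qquad\|v_i\|=1+O(h\varepsilon).$$

By (F2), the eigenvalues of $X$ can be numbered so that $|\tilde\lambda_i-\lambda_i|\le(h+1)2^{K'}\varepsilon$. If $\Pi_i$ is the spectral projector for $\lambda_i$, regularity gives
$$\|v_i-\Pi_iv_i\|\le2^{2K}\|(X-\lambda_iI)v_i\|\le2^{O(K)}\varepsilon.$$
For large $C$, this gives the required accuracy.

*Cost.* The orders of the nodes at any level sum to at most $n$. So each of the $O(\log n)$ levels costs $\tilde O(n^\omega K)$. We abort a failed run if it exceeds the bounds on time or word length. ∎

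## 7. Proof of Theorem 1, and optimality

*Proof of Theorem 1.* Apply (F1) with
$$\gamma=\delta/16,\qquad x=10n^{3/2}/\gamma,\qquad y=(\gamma/n)^{10}.$$
The failure probability is below $0.13$.

On success, $X=(A+\gamma G)/4$ satisfies $\|X\|\le1/2$ and $\|A-4X\|\le\delta/4$. It is $K$-regular for $K=\lceil C(b+\log n)\rceil$, for every sufficiently large constant $C$. Sample $G$ as in Section 6, with failure probability below $0.01$, and apply Proposition 10. The total failure probability is below $1/4$.

We obtain $V$ and $D$ within $4n2^{-K}$ of an exact diagonalization $4X=V_0D_0V_0^{-1}$ in which $V_0$ has unit columns. Normalizing the columns of an eigenvector matrix of condition number at most $x$ gives $\|V_0\|\le\sqrt n$ and $\|V_0^{-1}\|\le x$. Hence $\kappa(V_0)\le160n^2/\delta$.

For the Schur form, factor $V_0^*V_0=LL^*$ and put
$$U_0=V_0L^{-*},\qquad T_0=L^*D_0L^{-*}.$$
Then $U_0$ is unitary, $T_0$ is upper triangular, and $4X=U_0T_0U_0^*$. Compute $U$ and $T$ from $V$ and $D$ by these formulas, using Lemma 3.

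These formulas, and the map $(V,D)\mapsto VDV^{-1}$, have local Lipschitz constants $(n/\delta)^{O(1)}$. The exponent does not depend on $C$. Taking $C$ large therefore gives all the stated inequalities. The cost is $\tilde O(n^\omega K)=\tilde O(n^\omega b)$. ∎

The converse uses the familiar block-triangular embedding of a matrix product.

**Proposition 11.** Multiplying two $n\times n$ matrices of $b$-bit integers reduces to one diagonalization, in the sense of Theorem 1, of order $3n$ with backward error $2^{-O(b+\log n)}$. The reduction takes $\tilde O(n^2b)$ further bit operations.

*Proof.* Given the factors $A$ and $B$, put
$$Z=\begin{pmatrix}0&A&0\\0&0&B\\0&0&\operatorname{diag}(1,\dots,n)\end{pmatrix}.$$
Each $j\in\{1,\dots,n\}$ is a simple eigenvalue of $Z$. Its eigenvector and spectral projector are
$$x_j=(ABe_j/j^2,\ Be_j/j,\ e_j),\qquad\Pi_j=x_je_{2n+j}^T.$$
Choose $R=2^{O(b+\log n)}$ to bound $n$, $\|Z\|$, every $\|x_j\|$, and the resolvent of $Z$ on every circle $|z-j|=1/2$. This is possible because $Z$ is block triangular with three diagonal blocks, each of which is diagonal.

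Scale $Z$, diagonalize it, and scale back, to get $Z+E=VDV^{-1}$ with $\|E\|\le R^{-5}/16$. Each circle encloses exactly one entry of $D$. By the resolvent identity, the corresponding projector is within $\varepsilon=R^{-3}/16$ of $\Pi_j$.

The corresponding column $v$ of $V$ therefore satisfies $\|v-v_{2n+j}x_j\|\le\varepsilon\|v\|$. It follows that
$$\|v/v_{2n+j}-x_j\|\le2\varepsilon R\le1/(8n^2).$$
Multiply the first block of $v/v_{2n+j}$ by $j^2$ and round to integers. This recovers column $j$ of $AB$ exactly. ∎

Thus, for any $\alpha\ge2$, a diagonalization algorithm of bit cost $\tilde O(n^\alpha b)$ gives a matrix multiplication algorithm with the same cost and success probability.
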